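\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\id}{\mathrm{id}}
\newcommand{\oB}{\overline B}

\begin{document}

\title{Bi-Lipschitz straightening of quasi-isometries in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every quasi-isometry between simply connected complete $4$-manifolds of pinched negative curvature lies at bounded distance from a volume-preserving bi-Lipschitz diffeomorphism. This settles the dimension left out of a theorem of Xie. It follows that every quasiconformal homeomorphism of the first Heisenberg group extends to a bi-Lipschitz diffeomorphism of the complex hyperbolic plane. We also straighten Kobayashi quasi-isometries between pseudoconvex domains of finite type in $\C^2$.
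\end{abstract}
\maketitle

\section{Introduction}

A classical problem of geometric function theory is to extend a quasiconformal map of the sphere at infinity to a bi-Lipschitz homeomorphism of the space that the sphere bounds. For the real hyperbolic space of dimension $n$ it was solved by Beurling and Ahlfors \cite{BA} when $n=2$, by Ahlfors \cite{Ah} when $n=3$, by Carleson \cite{Car} when $n=4$, and by Tukia and V\"ais\"al\"a \cite{TV} in general.

In variable negative curvature, such a boundary map extends to a quasi-isometry \cite{Pa,BS}. The problem therefore becomes the following.

\smallskip
\emph{Does every quasi-isometry between Hadamard manifolds of pinched negative curvature lie at bounded distance from a bi-Lipschitz homeomorphism?}
\smallskip

The corresponding statement for nets follows from work of Whyte \cite{Wh}. Benoist and Hulin \cite{BH} found a harmonic map at bounded distance, but their theorem does not give injectivity. The closest result is due to Xie \cite{Xie}. He gave a positive answer for universal covers of closed negatively curved manifolds of dimension different from $4$. He deduced that quasiconformal maps of the Heisenberg groups of dimension at least $5$ extend to complex hyperbolic space.

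In dimension $4$, Sullivan's theorem \cite{Su} on the approximation of homeomorphisms by locally bi-Lipschitz ones is false, by Donaldson and Sullivan \cite{DS}. To our knowledge the question has remained open in this dimension, even for the complex hyperbolic plane. We answer it here, with a stronger conclusion.

\begin{thm}\label{main}
Let $X$ and $Y$ be complete simply connected Riemannian $4$-manifolds with sectional curvatures in $[-b^2,-a^2]$, where $0<a\le b$. Let $F:X\to Y$ be a $(\lambda,c)$-quasi-isometry. Then there is a volume-preserving $L$-bi-Lipschitz $C^\infty$ diffeomorphism $\Phi:X\to Y$ such that
\[
d(\Phi(x),F(x))\le L\qquad\text{for all }x\in X.
\]
The constant $L$ depends only on $a,b,\lambda,c$.
\end{thm}

Together with \cite{Xie}, this gives a positive answer for universal covers of closed negatively curved manifolds in every dimension. It also gives the missing case of the extension theorem for Heisenberg groups. We identify the first Heisenberg group, with its Carnot--Carath\'eodory metric, with the boundary of the unit ball $\mathbb B^2\subset\C^2$ minus a point.

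\begin{cor}\label{heis}
Every $K$-quasiconformal homeomorphism of the first Heisenberg group extends to a homeomorphism of $\overline{\mathbb B^2}$ whose restriction to $\mathbb B^2$ is a volume-preserving $L(K)$-bi-Lipschitz diffeomorphism for the complex hyperbolic metric.
\end{cor}

Theorem \ref{main} rests on a statement in which curvature plays no role. It concerns manifolds $X=X_0\cup(S\times[0,\infty))$ in which $X_0$ is compact and the slices $S\times\{t\}$ have bounded geometry and grow exponentially. We say that such a manifold has an \emph{expanding collar}; see Definition \ref{collar}.

\begin{thm}\label{straight}
Let $X=X_0\cup(S\times[0,\infty))$ and $Y=Y_0\cup(S'\times[0,\infty))$ be Finsler $4$-manifolds with expanding collars. Let $F:X\to Y$ be a quasi-isometry and $f:S\to S'$ a homeomorphism such that
\begin{equation}\label{track}
\sup_{\xi\in S,\ t\ge0}d\big(F(\xi,t),\{f(\xi)\}\times[0,\infty)\big)<\infty .
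\end{equation}
Then there is a diffeomorphism $\Phi$ between the complements of compact subsets of $X$ and $Y$ such that $\|d\Phi\|$, $\|d\Phi^{-1}\|$ and $d(\Phi,F)$ are bounded.

If $f$ is a uniform limit of boundary values of diffeomorphisms $X_0\to Y_0$, then $\Phi$ can be taken to be a diffeomorphism of $X$ onto $Y$.
\end{thm}

This applies to the Kobayashi metric $K_\Omega$ of a pseudoconvex domain of finite type in $\C^2$. Such domains are Gromov hyperbolic by Fiacchi \cite{Fi}, and their quasi-isometries have bi-H\"older boundary values by Liu, Pu and Wang \cite{LPW}.

\begin{thm}\label{kob}
Let $\Omega_1,\Omega_2\subset\C^2$ be smoothly bounded pseudoconvex domains of finite type, and let $F:\Omega_1\to\Omega_2$ be a quasi-isometry for the Kobayashi distances. Then $F$ lies at bounded distance from a diffeomorphism $\Phi$ between the complements of compact subsets of $\Omega_1$ and $\Omega_2$ which satisfies
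\[
L^{-1}K_{\Omega_1}(z,v)\le K_{\Omega_2}(\Phi(z),d\Phi_z v)\le L\,K_{\Omega_1}(z,v)
\]
for some $L$. If $\overline\Omega_1$ and $\overline\Omega_2$ are diffeomorphic to the closed ball, then $\Phi$ can be taken to be a bi-Lipschitz diffeomorphism of $\Omega_1$ onto $\Omega_2$.
\end{thm}

\begin{rmk}
We never approximate a four-dimensional homeomorphism. We smooth the three-dimensional boundary map once for each scale, and join consecutive smoothings by isotopies. Combining three-dimensional approximation with a compactness argument is Carleson's idea \cite{Car}; see also \cite{TV,Ki,Xie}. Two points make it work here, where there are no dilations or dyadic cubes. One is a family of hypersurfaces in $Y$ on which the boundary map has a fixed modulus of continuity. The other is that the threshold in the isotopy statement, Proposition \ref{isotopy}, does not depend on any bounds for derivatives.
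\end{rmk}

Section 2 contains the definitions and the topological theorems that we quote. Section 3 proves uniform versions of these theorems. Theorem \ref{straight} is proved in Section 4, and the other results are deduced in Section 5.

\section{Preliminaries}

\subsection{Notation}
(1) $B_\rho$ is the open ball of radius $\rho$ about $0$ in $\R^3$. The open $\eta$-neighborhood of a set $A$ is $A^\eta$. Smooth means $C^\infty$.

(2) A map $F:X\to Y$ is a $(\lambda,c)$-\emph{quasi-isometry} if its image is $c$-dense and
\[
\lambda^{-1}d(x,y)-c\le d(F(x),F(y))\le\lambda d(x,y)+c .
\]

(3) We write $u\lesssim v$ if $u\le Cv$, and $u\asymp v$ if $u\lesssim v\lesssim u$.

(4) An \emph{embedding} of an open subset of $\R^3$ is a continuous injection into $\R^3$. It is an open map. By the Jordan--Brouwer theorem, two embeddings of a ball that agree outside a compact subset have the same image. Hence, if an embedding is replaced on a ball by another one that agrees with it outside a compact subset of the ball, the result is an embedding with the same image. We use this without comment.

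(5) For open $U\subset B_4$, let $\mathcal E(U)$ be the space of embeddings of $B_4$ that restrict to diffeomorphisms of $U$ onto its image. It carries the metrizable topology of locally uniform convergence on $B_4$ together with $C^\infty_{\rm loc}$ convergence on $U$.

\subsection{Topology in dimension three}
We use three classical theorems. The first is the relative smoothing theorem, which comes from the work of Moise, Bing and Munkres \cite{Mo,Bi,Mu}; see also \cite[Essay V]{KS}.

\begin{thm}\label{moise}
Let $h:M\to M'$ be a homeomorphism of smooth $3$-manifolds without boundary, which is a local diffeomorphism near a closed set $A$. Let $\varepsilon:M\to(0,\infty)$ be continuous. Then there is a diffeomorphism $g:M\to M'$ with $g=h$ on $A$ and $d(g(x),h(x))<\varepsilon(x)$ for all $x$.
\end{thm}

\begin{thm}[Edwards--Kirby {\cite[Theorem 5.1]{EK}}]\label{ek}
Let $W\subset\R^3$ be open, $E\subset W$ compact, $D\subset\R^3$ closed and $D'$ a neighborhood of $D$. Give the space of embeddings of $W$ the compact-open topology. On a neighborhood of the inclusion there is a continuous map $l\mapsto l'$ into this space, fixing the inclusion, such that
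\begin{enumerate}
\item $l'=\id$ on $E$;
\item $l'=l$ outside a fixed compact subset of $W$;
\item if $l=\id$ on $D'\cap W$, then $l'=\id$ on $D\cap W$.
\end{enumerate}
\end{thm}

\begin{thm}[Cerf \cite{Ce}]\label{cerf}
Every diffeomorphism of $S^3$ is smoothly isotopic to an orthogonal map. Every diffeomorphism of $\R^3$ supported in $\oB_2$ is smoothly isotopic to the identity through diffeomorphisms supported in $\oB_3$.
\end{thm}

\subsection{Uniform families}

\begin{defn}
A \emph{uniform family} is a family of closed connected smooth $3$-manifolds $M_i$ with continuous Riemannian metrics, together with a smooth chart $\kappa_x:B_1\to M_i$, $\kappa_x(0)=x$, for each $x\in M_i$, such that
\begin{enumerate}
\item $\Lambda^{-1}|v|\le|d\kappa_x v|\le\Lambda|v|$ for all tangent vectors $v$ of $B_1$;
\item the derivatives of order $m$ of the transition maps $\kappa_y^{-1}\circ\kappa_x$ are bounded by $C_m$.
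\end{enumerate}
The constants $\Lambda$ and $C_m$ must not depend on $i,x,y$.
\end{defn}

By (1), the set $\kappa_x(B_\rho)$ contains the metric ball of radius $\rho/\Lambda$ about $x$, and $\kappa_x$ is $\Lambda$-bi-Lipschitz on $B_{1/2}$. Comparing volumes, first in one chart and then along chains of charts, shows that a ball of radius $R$ contains a bounded number of $r$-separated points. The bound depends only on $R,r,\Lambda$.

Let $M_i$ and $M_i'$ be uniform families. Homeomorphisms $f_i:M_i\to M_i'$ are called \emph{bi-uniform} if all $f_i$ and $f_i^{-1}$ have a common modulus of continuity. They are called \emph{uniformly smooth} on open sets $O_i$ if they are local diffeomorphisms there and, in the given charts, their derivatives of each order and the inverses of their differentials are bounded on $O_i$ independently of $i$. When no sets are named we mean $O_i=M_i$. Both properties pass to compositions and inverses.

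\subsection{Expanding collars}
By a Finsler metric we mean an upper semicontinuous, absolutely homogeneous length function on tangent vectors which is locally comparable to a Riemannian one. Distances are infima of lengths of paths.

\begin{defn}\label{collar}
A connected Finsler $4$-manifold $X$ has an \emph{expanding collar} if $X=X_0\cup(S\times[0,\infty))$, where $X_0$ is a compact smooth domain with connected boundary $S=S\times\{0\}$, and the following holds. On the collar the metric is comparable to $(dt^2+|\cdot|_t^2)^{1/2}$, where the $|\cdot|_t$ are Riemannian norms on $S$, jointly continuous in the point and in $t$, such that:
\begin{enumerate}
\item there are $a,b>0$ with $e^{as}|v|_t\lesssim|v|_{t+s}\lesssim e^{bs}|v|_t$ for all $s,t\ge0$;
\item there are smooth charts $\kappa_{\xi,t}:B_1\to S$ with $\kappa_{\xi,t}(0)=\xi$ and
\[
\Lambda^{-1}|v|\le|d\kappa_{\xi,t}v|_t\le\Lambda|v|,
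\]
for which the derivatives of order $m$ of $\kappa_{\eta,t'}^{-1}\circ\kappa_{\xi,t}$ are bounded by $C_{m,R}$ whenever $|t-t'|\le R$.
\end{enumerate}
\end{defn}

Let $d_t$ be the distance on $S$ defined by $|\cdot|_t$.

\begin{lemma}\label{level}
We have $|t-t'|\lesssim d((\xi,t),(\eta,t'))\lesssim d_t(\xi,\eta)+|t-t'|$. Moreover, for each $R$ there is $R'$ such that $d((\xi,t),(\eta,t'))\le R$ implies $d_t(\xi,\eta)\le R'$.
\end{lemma}

\begin{proof}
The function $t$, extended by $0$ on $X_0$, is Lipschitz. This gives the first inequality, and the second is clear. Now take a path of length at most $R+1$ between the two points. Along it $t$ varies by a bounded amount. If the path stays in the collar, its projection to $S$ has bounded $|\cdot|_t$-length by (1). Otherwise $t$ is bounded, and so is the diameter of $(S,d_t)$.
\end{proof}

\section{Uniform smoothing in dimension three}

We begin with a version of Theorem \ref{moise} for compact families.

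\begin{lemma}\label{local}
Let $1<\rho<2$ and $\varepsilon>0$. Let $P\subset\oB_2$ be compact, $U\subset B_4$ an open neighborhood of $P$, and $\mathcal F\subset\mathcal E(U)$ compact. Then there is a compact set $\mathcal G\subset\mathcal E(B_\rho)$ such that every $h\in\mathcal F$ admits $g\in\mathcal G$ with
\[
g=h\ \text{ on }P\cup(B_4\setminus B_2),\qquad |g-h|<\varepsilon .
\]
\end{lemma}

\begin{proof}
We may assume $U\subset B_3$. Fix $h_0\in\mathcal F$. It suffices to construct $g$ as a continuous function of $h$ on a neighborhood of $h_0$, since finitely many compact neighborhoods of this kind cover $\mathcal F$.

Choose $\rho<\rho_1<\rho_2<2$ and a compact neighborhood $Q\subset U$ of $P$. Apply Theorem \ref{moise} to $h_0:B_{\rho_1}\to h_0(B_{\rho_1})$, relative to $Q\cap B_{\rho_1}$, with control function $\min\{\varepsilon/2,\rho_1-|x|\}$. Extend the result by $h_0$. We obtain $g_0\in\mathcal E(B_{\rho_1})$ with
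\[
g_0=h_0\ \text{ on }Q\cup(B_4\setminus B_{\rho_1}),\qquad|g_0-h_0|\le\varepsilon/2 .
\]

Choose $\chi\in C_c^\infty(U)$ equal to $1$ on $Q$. For $h$ near $h_0$, the embedding $k=h_0^{-1}\circ h$ is defined on $B_3$. It is uniformly close to the inclusion, and it is $C^\infty$-close to it near the support of $\chi$. Therefore
\[
\sigma=\id+\chi\cdot(k-\id)
\]
is a diffeomorphism of $\R^3$. It depends continuously on $h$ in the $C^\infty$ topology and equals $k$ on $Q$. The embedding $l=\sigma^{-1}\circ k$ of $B_3$ is close to the inclusion and equals it on $Q$.

Apply Theorem \ref{ek} with $W=B_{\rho_2}$, $E=\oB_\rho$, $D=P$ and $D'=Q$, and extend $l'$ by $l$ to $B_3$. Then $l'=\id$ on $\oB_\rho\cup P$. Put
\[
g=g_0\circ\sigma\circ l'\quad\text{on }B_3 .
\]
If $h$ is close enough to $h_0$, then $k(P)\subset Q$, the set $k(B_3\setminus B_{\rho_2})$ misses $B_{\rho_1}$, and $\sigma(\oB_\rho)\subset B_{\rho_1}$. The first two facts give $g=g_0\circ k=h$ on $P\cup(B_3\setminus B_{\rho_2})$. So $g$ extends by $h$ to an embedding of $B_4$. By the third, $g=g_0\circ\sigma$ is a smooth embedding on $B_\rho$.

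The map $h\mapsto g\in\mathcal E(B_\rho)$ is continuous and sends $h_0$ to $g_0$. Hence $|g-h|<\varepsilon$ for $h$ near $h_0$.
\end{proof}

The next two propositions use the same covering, which we now describe. Let $M$ belong to a uniform family, and fix $0<r\le1/16$. Choose a maximal $(r/\Lambda)$-separated set $\{x_\alpha\}\subset M$ and put
\[
\iota_\alpha(p)=\kappa_{x_\alpha}(rp),\qquad p\in B_4 .
\]
The sets $\iota_\alpha(B_1)$ cover $M$, and each $\iota_\alpha(B_4)$ meets boundedly many of the sets $\iota_\beta(B_4)$. So we can color the indices with colors $1,\dots,N$, with $N$ independent of $M$, in such a way that the sets $\iota_\alpha(B_4)$ of each color are disjoint.

Let $A_j$ be the union of the sets $\iota_\alpha(\oB_1)$ of color at most $j$, and put $\eta_j=2^{-j}r/(8\Lambda)$. Then $A_0=\emptyset$, $A_N=M$, and
\begin{equation}\label{grow}
A_{j+1}^{\eta_{j+1}}\subset A_j^{\eta_j/2}\cup\bigcup_{\alpha\text{ of color }j+1}\iota_\alpha(B_{9/8}).
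\end{equation}

For each $\alpha$ of color $j+1$ there are a compact set $P\subset\oB_2$ and an open set $U\subset B_3$ with
\begin{equation}\label{PU}
\iota_\alpha^{-1}\big(A_j^{\eta_j/2}\big)\cap\oB_2\subset P\subset U\subset\iota_\alpha^{-1}\big(A_j^{\eta_j}\big),
\end{equation}
such that $(P,U)$ belongs to a \emph{finite} list independent of $M$ and $\alpha$. Indeed, fix a cubical grid of mesh $\mu<1$ with $3\Lambda r\mu<\eta_N/2$. Take the union of the closed cubes that meet the left-hand side of \eqref{PU}. Let $P$ be its intersection with $\oB_2$, and let $U=P^\mu$.

\begin{proposition}\label{smooth}
Let $f_i:M_i\to M_i'$ be bi-uniform homeomorphisms between uniform families. For every $\varepsilon>0$ there are uniformly smooth diffeomorphisms $\varphi_i:M_i\to M_i'$ with $d(\varphi_i,f_i)\le\varepsilon$.
\end{proposition}

\begin{proof}
We omit the index $i$; all bounds will be independent of it. We may assume $\varepsilon<1/(4\Lambda)$, where $\Lambda$ serves both families. Choose $r$ so small that $f(\iota_\alpha(B_4))$ lies within distance $1/(4\Lambda)$ of $f(x_\alpha)$.

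We construct bi-uniform homeomorphisms $f^{(0)}=f,f^{(1)},\dots,f^{(N)}$ such that $d(f^{(j)},f)\le j\varepsilon/N$ and $f^{(j)}$ is uniformly smooth on $A_j^{\eta_j}$. Then $\varphi=f^{(N)}$ is as required.

Suppose that $f^{(j)}$ is given. For $\alpha$ of color $j+1$, consider
\[
h_\alpha=(\kappa'_{f(x_\alpha)})^{-1}\circ f^{(j)}\circ\iota_\alpha:B_4\to B_{1/2}.
\]
These maps and their inverses have a common modulus of continuity, so all their limits are embeddings. By \eqref{PU} and the Arzel\`a--Ascoli theorem, those $h_\alpha$ that correspond to a given pair $(P,U)$ lie in a compact subset of $\mathcal E(U)$.

Apply Lemma \ref{local} to each of the finitely many pairs, with $\rho=3/2$ and accuracy $\varepsilon/(N\Lambda)$. Replace each $h_\alpha$ by the resulting $g_\alpha$. The changes take place in disjoint balls and preserve their images. They define a homeomorphism $f^{(j+1)}$ within distance $\varepsilon/N$ of $f^{(j)}$.

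The maps $h_\alpha^{-1}\circ g_\alpha$ are supported in $\oB_2$ and lie in a compact set of homeomorphisms of $\oB_2$. Hence the maps $f^{(j+1)}$ are bi-uniform. They agree with $f^{(j)}$ on $A_j^{\eta_j/2}$ by \eqref{PU}. They are uniformly smooth on the sets $\iota_\alpha(B_{9/8})$, because the $g_\alpha$ lie in a compact subset of $\mathcal E(B_{3/2})$. Now \eqref{grow} completes the induction.
\end{proof}

A family of smooth isotopies, parametrized by $s\in[0,1]$, is called \emph{bounded} if the isotopies are stationary near $s=0$ and $s=1$, their time-$s$ maps are uniformly smooth, and their derivatives of each order in space and time are uniformly bounded.

\begin{lemma}\label{ucerf}
If the diffeomorphisms in either part of Theorem \ref{cerf} range over a $C^\infty$-compact set of diffeomorphisms, then the isotopies can be chosen to form a bounded family.
\end{lemma}

\begin{proof}
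Fix an isotopy for one diffeomorphism $q_0$. Every $q$ that is $C^1$-close to $q_0$ is joined to $q_0$ through diffeomorphisms by moving each $q(x)$ along the short geodesic to $q_0(x)$. Concatenate the two isotopies, using a fixed reparametrization that is stationary near the endpoints of each. Finitely many $q_0$ suffice.
\end{proof}

\begin{proposition}\label{isotopy}
Let $M_i$ be a uniform family. There is $\varepsilon_0>0$, depending only on its constants, with the following property. If $k_i:M_i\to M_i$ are uniformly smooth diffeomorphisms with $d(k_i,\id)\le\varepsilon_0$, then there is a bounded family of isotopies from $\id$ to $k_i$.
\end{proposition}

\begin{proof}
Again we omit $i$. Use the covering with $r=1/16$. We first prove the following claim.

\smallskip
\emph{For $0\le j<N$ and $\varepsilon'>0$ there is $\varepsilon''>0$, depending only on $\varepsilon'$ and the constants of the family, with this property. Suppose that the diffeomorphisms $k$ are uniformly smooth, that $d(k,\id)\le\varepsilon''$, and that $k=\id$ on $A_j^{\eta_j}$. Then there are diffeomorphisms $q$, joined to $\id$ by a bounded family of isotopies, such that $d(k\circ q,\id)\le\varepsilon'$ and $k\circ q=\id$ on $A_{j+1}^{\eta_{j+1}}$.}
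\smallskip

For $\alpha$ of color $j+1$, put $l=r^{-1}\kappa_{x_\alpha}^{-1}\circ k\circ\iota_\alpha$. If $\varepsilon''$ is small, then $l$ is defined on $B_4$, satisfies $|l-\id|\le\Lambda\varepsilon''/r$, and equals $\id$ on $U$. For a given pair $(P,U)$, these maps have compact closure $\mathcal L$ in $\mathcal E(B_4)$. All members of $\mathcal L$ have the same two properties.

Fix a compact neighborhood $D\subset U$ of $P$. Apply Theorem \ref{ek} with $W=B_{3/2}$, $E=\oB_{5/4}$, this $D$, and $D'=U$. For small $\varepsilon''$ the map $l\mapsto l'$ is defined on $\mathcal L$, and after extending $l'$ by $l$ we have
\[
|l'-\id|\le\varepsilon'/(2\Lambda r).
\]
This smallness condition involves only $\varepsilon'$, $\Lambda$ and the finite list of pairs. In particular it does not involve the derivatives of $k$.

We have $l'=\id$ on $D\cup\oB_{5/4}$ and $l'=l$ outside $B_{3/2}$. So the maps $l'$ form a compact subset of $\mathcal E(U^*)$, where
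\[
U^*=\operatorname{int}D\cup B_{5/4}\cup(B_4\setminus\oB_{3/2}).
\]
Apply Lemma \ref{local} with $\rho=9/5$, accuracy $\varepsilon'/(2\Lambda r)$, and the compact set
\[
P^*=P\cup\oB_{9/8}\cup(\oB_2\setminus B_{8/5})\subset U^*.
\]
The resulting maps $l''$ lie in a compact subset of $\mathcal E(B_{9/5})$. They equal $l$ outside $B_{8/5}$ and equal $\id$ on $P\cup\oB_{9/8}$.

Consequently the maps $l^{-1}\circ l''$ lie in a compact set of diffeomorphisms supported in $\oB_2$. Transplant them by the charts $\iota_\alpha$ of color $j+1$ to obtain $q$. Lemma \ref{ucerf} supplies the isotopies, and \eqref{grow} and \eqref{PU} show that $k\circ q=\id$ on $A_{j+1}^{\eta_{j+1}}$. This proves the claim.

Put $\varepsilon_N=1$. Going downwards, let $\varepsilon_j$ be the number $\varepsilon''$ that the claim associates with $j$ and $\varepsilon'=\varepsilon_{j+1}$. If $d(k,\id)\le\varepsilon_0$, then $N$ applications of the claim give $k\circ q_0\circ\dots\circ q_{N-1}=\id$. Composing the isotopies of the $q_j$ and taking inverses gives the required isotopy.
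\end{proof}

\section{Straightening of quasi-isometries}

In this section we prove Theorem \ref{straight}. Objects attached to $Y$ carry a prime. We may use the same constants $a,b,\Lambda$ for both collars.

By \eqref{track} we can choose numbers $H(\xi,t)\ge0$ such that $F(\xi,t)$ lies at bounded distance from $(f(\xi),H(\xi,t))$. No regularity of $H$ is assumed. Note that $H(\cdot,0)$ is bounded.

\begin{lemma}\label{height}
There are $\nu\ge1$ and $C>0$ such that
\begin{equation}\label{mono}
s/\nu-C\le H(\xi,t+s)-H(\xi,t)\le\nu s+C\qquad(s,t\ge0).
\end{equation}
For each $R$ there is $R'$ such that
\begin{align}
d_t(\xi,\eta)\le R&\ \Longrightarrow\ |H(\xi,t)-H(\eta,t)|+d'_{H(\xi,t)}(f(\xi),f(\eta))\le R',\label{fwd}\\
d'_{H(\xi,t)}(f(\xi),f(\eta))\le R&\ \Longrightarrow\ d_t(\xi,\eta)\le R'.\label{bwd}
\end{align}
\end{lemma}

\begin{proof}
By Lemma \ref{level}, the maps $H(\xi,\cdot)$ are quasi-isometric embeddings of $[0,\infty)$ into itself, with uniform constants. Suppose that $H(\xi,t+s)<H(\xi,t)$. Since $H(\xi,\cdot)$ tends to infinity and has bounded jumps, it comes within a bounded distance of $H(\xi,t)$ at some time $t'\ge t+s$. Then $s\le t'-t$ is bounded. This proves \eqref{mono}.

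Statement \eqref{fwd} follows from Lemma \ref{level}, applied first in $X$ and then in $Y$.

For \eqref{bwd}, use \eqref{mono} and the boundedness of $H(\cdot,0)$ to find $t'$ such that $|H(\eta,t')-H(\xi,t)|$ is bounded. Then $F(\eta,t')$ and $F(\xi,t)$ are at a distance bounded in terms of $R$. The same is therefore true of $(\eta,t')$ and $(\xi,t)$, and Lemma \ref{level} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{straight}]
\emph{Step 1: hypersurfaces in $Y$.} Let $T\ge1$ be a constant to be fixed below. For $k\ge1$ and $\zeta\in S'$, put
\[
H_k(\zeta)=H(f^{-1}(\zeta),kT),\qquad\kappa^k_\zeta=\kappa'_{\zeta,H_k(\zeta)} .
\]
By \eqref{bwd} followed by \eqref{fwd}, there is a constant $C_*$, independent of $k$ and $T$, such that
\begin{equation}\label{slow}
|H_k-H_k(\zeta)|\le C_*\quad\text{on }\kappa^k_\zeta(B_1).
\end{equation}
So if two of the charts $\kappa^k_\zeta$ overlap, their levels differ by at most $2C_*$. Their metrics are then comparable, and their transition map has uniformly bounded derivatives.

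For a small constant $r$, take a maximal set $\{\zeta_\alpha\}$ for which the sets $\kappa^k_{\zeta_\alpha}(B_r)$ are disjoint. It is finite, because $H_k$ is bounded. Every $\zeta\in S'$ is within $d'_{H_k(\zeta_\alpha)}$-distance $Cr$ of some $\zeta_\alpha$. If $Cr<1/(4\Lambda)$, the sets $\kappa^k_{\zeta_\alpha}(B_{1/4})$ therefore cover $S'$. By \eqref{slow} and the packing bound of Section 2.3, each point lies in boundedly many of the sets $\kappa^k_{\zeta_\alpha}(B_1)$.

Fix $\chi\in C_c^\infty(B_{1/2})$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/4}$. Put
\[
\chi_\alpha=\chi\circ(\kappa^k_{\zeta_\alpha})^{-1},\qquad
h_k=\frac{\sum_\alpha H_k(\zeta_\alpha)\chi_\alpha}{\sum_\alpha\chi_\alpha}.
\]
By \eqref{slow}, $|h_k-H_k|\le C_*$. The derivatives of positive order of $h_k$ in the chart $\kappa^k_\zeta$ are uniformly bounded, as one sees by subtracting the constant $H_k(\zeta)$ from all the coefficients. Put $h_0=0$. By \eqref{mono} we can now fix $T$ so large that
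\begin{equation}\label{gap}
1\le h_{k+1}-h_k\le C\qquad(k\ge0).
\end{equation}

For $k\ge1$, let $M_k$ be $S$ with the norm $|\cdot|_{kT}$ and the charts $\kappa_{\xi,kT}$. Let $M_k'$ be $S'$ with the norm $|\cdot|'_{h_k(\zeta)}$ at $\zeta$ and the charts $\kappa^k_\zeta$. These are uniform families. The identity maps $M_k\to M_{k+1}$ and $M'_k\to M'_{k+1}$ are uniformly smooth.

\smallskip
\emph{Step 2: the maps $f:M_k\to M_k'$ are bi-uniform.} Write $t=kT$. Small distances from $f(\xi)$ in $M'_k$ are comparable to those measured by $d'_{H(\xi,t)}$, since both can be read in the chart $\kappa^k_{f(\xi)}$. Let $s$ be large.

If $d_t(\xi,\eta)\le e^{-bs}$, then $d_{t+s}(\xi,\eta)\lesssim1$. By \eqref{fwd}, $d'_{H(\xi,t+s)}(f(\xi),f(\eta))\lesssim1$. Now \eqref{mono} and Definition \ref{collar}(1) give
\[
d'_{H(\xi,t)}(f(\xi),f(\eta))\lesssim e^{-as/\nu}.
\]

Conversely, if $d'_{H(\xi,t)}(f(\xi),f(\eta))\le e^{-b\nu s}$, then $d'_{H(\xi,t+s)}(f(\xi),f(\eta))\lesssim1$. By \eqref{bwd}, $d_{t+s}(\xi,\eta)\lesssim1$, and so $d_t(\xi,\eta)\lesssim e^{-as}$.

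The implied constants do not depend on $k$ or $s$, which proves the assertion.

\smallskip
\emph{Step 3: the map near infinity.} Let $\varepsilon_0$ be given by Proposition \ref{isotopy} for the family $M_k$. For small $\varepsilon>0$, Proposition \ref{smooth} gives uniformly smooth diffeomorphisms $\varphi_k:M_k\to M_k'$ within distance $\varepsilon$ of $f$. If $\eta=\varphi_k^{-1}(\varphi_{k+1}(\xi))$, then in $M_k'$ we have
\begin{equation}\label{close}
d(f(\eta),f(\xi))\le d(f(\eta),\varphi_k(\eta))+d(\varphi_{k+1}(\xi),f(\xi))\le C\varepsilon ,
\end{equation}
with $C$ independent of $\varepsilon$ and $k$. By Step 2 we can fix $\varepsilon$ so small that $\varphi_k^{-1}\circ\varphi_{k+1}$ is within $\varepsilon_0$ of the identity of $M_k$ for every $k$.

These maps are uniformly smooth. Proposition \ref{isotopy} gives a bounded family of isotopies $I_{k,s}$ from $\id$ to $\varphi_k^{-1}\circ\varphi_{k+1}$. Define
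\[
\psi_t=\varphi_k\circ I_{k,\,t/T-k}\qquad(kT\le t\le(k+1)T,\ k\ge1).
\]
Since the isotopies are stationary near their endpoints, $\psi_t$ is a smooth path of diffeomorphisms $S\to S'$.

Fix a smooth nondecreasing function $\beta$ which is $0$ on $(-\infty,1/3]$ and $1$ on $[2/3,\infty)$. Put
\[
h(\zeta,t)=\frac tT+\sum_{k\ge0}\big(h_{k+1}(\zeta)-h_k(\zeta)-1\big)\,\beta\Big(\frac tT-k\Big).
\]
Then $h(\cdot,kT)=h_k$, and \eqref{gap} gives $1/T\le\partial_th\le C$. Finally put
\begin{equation}\label{Phi}
\Phi(\xi,t)=\big(\psi_t(\xi),\,h(\psi_t(\xi),t)\big).
\end{equation}
This is a diffeomorphism of $S\times[T,\infty)$ onto $\{(\zeta,t):t\ge h_1(\zeta)\}$. It is the composition of
\[
(\xi,t)\mapsto(\psi_t(\xi),t)\qquad\text{and}\qquad(\zeta,t)\mapsto(\zeta,h(\zeta,t)).
\]

On the slab $kT\le t\le(k+1)T$, read both maps in the charts of $M_k$ and $M_k'$. Their derivatives of each positive order are uniformly bounded. Their differentials are block triangular, and the diagonal blocks have uniformly bounded inverses. The metrics of $X$ on the slab and of $Y$ on its image are uniformly comparable to the product metrics of $M_k\times\R$ and $M'_k\times\R$. Thus $\|d\Phi\|$ and $\|d\Phi^{-1}\|$ are bounded.

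The point $\Phi(\xi,kT)=(\varphi_k(\xi),h_k(\varphi_k(\xi)))$ is at bounded distance from the point $(f(\xi),H(\xi,kT))$, and hence from $F(\xi,kT)$. Both $\Phi$ and $F$ send vertical segments of length $T$ to sets of bounded diameter. So $d(\Phi,F)$ is bounded, and the first assertion is proved.

\smallskip
\emph{Step 4: the compact part.} Suppose that $G:X_0\to Y_0$ is a diffeomorphism and that $\varphi_0=G|_S$ is smoothly isotopic to $\varphi_1$. Use such an isotopy, stationary near its endpoints, as $\psi_t$ for $0\le t\le T$. Then \eqref{Phi} is a diffeomorphism between the whole collars, and it equals $(\varphi_0(\xi),t/T)$ near $t=0$. By uniqueness of collars we can change $G$ near $S$, keeping $G|_S$, so that it joins $\Phi$ smoothly. We get a diffeomorphism $X\to Y$. The bounds persist, because the added region is compact.

Under the second hypothesis of the theorem, choose $G$ with $\varphi_0$ within distance $\varepsilon$ of $f$ in $M_1'$. As in \eqref{close}, the map $\varphi_0^{-1}\circ\varphi_1$ is within $\varepsilon_0$ of the identity of $M_1$. Proposition \ref{isotopy} then gives the required isotopy.
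\end{proof}

\begin{rmk}\label{quant}
The propositions of Section 3 allow arbitrary index sets. Steps 1--3 can therefore be carried out simultaneously for any collection of data that share the collar constants, the quasi-isometry constants, and bounds for \eqref{track}, for $H(\cdot,0)$ and for the diameters of $(S,d_0)$ and $(S',d_0')$. All the resulting bounds are uniform over the collection.
\end{rmk}

\section{Extensions of mappings}

\subsection{Hadamard manifolds}
We say that a Hadamard manifold is \emph{regular} if its sectional curvatures lie in some interval $[-b^2,-a^2]$ with $a>0$, and each covariant derivative of its curvature tensor is bounded. In normal coordinates on balls of a fixed radius, the metric and the changes of coordinates then have uniformly bounded derivatives \cite{Ei}.

Fix a point $o$. Let $\varrho=d(o,\cdot)$, let $V=\nabla\varrho$, and let $A=\nabla V$. Then $AV=0$, and Hessian comparison gives
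\begin{equation}\label{hess}
a\le A\le b\coth(b\varrho)\quad\text{on }V^\perp .
\end{equation}

\begin{lemma}\label{had}
In a regular Hadamard $4$-manifold $X$, each $\nabla^m\varrho$ with $m\ge1$ is bounded on $\{\varrho\ge1/2\}$. If $S$ is the unit sphere of $T_oX$, then $(\xi,t)\mapsto\exp_o((1+t)\xi)$ is an expanding collar. All constants depend only on the curvature bounds.
\end{lemma}

\begin{proof}
Put $T_m=\nabla^m\varrho$. The tensors $T_1$ and $T_2$ are bounded by \eqref{hess}. Let $m\ge3$, and assume that $T_1,\dots,T_{m-1}$ are bounded. Differentiate $|\nabla\varrho|^2=1$ a total of $m$ times and commute derivatives. This gives
\[
(\nabla_VT_m)(v_1,\dots,v_m)+\sum_{i=1}^mT_m(v_1,\dots,Av_i,\dots,v_m)=O(1)
\]
for unit vectors $v_i$, because the other terms contain only $T_1,\dots,T_{m-1}$, the curvature and its derivatives.

Take an orthonormal eigenbasis of $A$ that contains $V$. The component $T_m(V,\dots,V)$ vanishes, since $\varrho$ is linear on radial geodesics. For every other component, the sum of the corresponding eigenvalues is at least $a$. Hence
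\[
V|T_m|^2\le-2a|T_m|^2+C|T_m| .
\]
Normal coordinates at $o$ bound $T_m$ on $\{\varrho=1/2\}$. So $T_m$ is bounded on $\{\varrho\ge1/2\}$.

The metric is $dt^2+|\cdot|_t^2$ by the Gauss lemma, and \eqref{hess} gives Definition \ref{collar}(1). In normal coordinates at the point $(\xi,t)$, the level set of $\varrho$ is a graph over a ball of fixed radius in its tangent space, with bounded derivatives. This follows from the first assertion and the implicit function theorem. Rescaling the ball to $B_1$ defines $\kappa_{\xi,t}$. The transition from a chart of level $t$ to a chart of level $t'$ is induced by the time $t'-t$ flow of $V$. The derivatives of this flow are bounded in terms of $|t'-t|$, which gives Definition \ref{collar}(2).
\end{proof}

We adjust the volume by Moser's method \cite{Mos}.

\begin{lemma}\label{vol}
Let $X$ be a regular Hadamard $4$-manifold. Let $J_0,J_1$ be smooth positive functions such that $J_i$, $1/J_i$ and $\nabla J_i$ are bounded. Then there is a bi-Lipschitz diffeomorphism $\Theta$ of $X$, at bounded distance from the identity, with $\Theta^*(J_1\,d\mathrm{vol})=J_0\,d\mathrm{vol}$. The bounds depend only on the given ones.
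\end{lemma}

\begin{proof}
Put $w=J_0-J_1$. In normal coordinates at $o$, with volume density $\theta$, the smooth radial field
\[
Z(x)=\frac{x}{\theta(x)}\int_0^1w(sx)\,\theta(sx)\,s^3\,ds
\]
satisfies $\operatorname{div}Z=w$. Both $Z$ and $\nabla Z$ are bounded on $\{\varrho\le1\}$. Outside this ball write $Z=uV$. Then
\[
Vu+(\Delta\varrho)u=w,\qquad
\nabla_V\nabla u+(\Delta\varrho+A)\nabla u=\nabla w-u\,\nabla\Delta\varrho .
\]
We have $\Delta\varrho\ge3a$ and $A\ge0$. So the first equation bounds $u$, and then the second, with Lemma \ref{had}, bounds $\nabla u$. Thus $Z$ and $\nabla Z$ are bounded on $X$.

Let $J_s=(1-s)J_0+sJ_1$. The time-dependent field $Z/J_s$ is bounded in $C^1$. Its flow $\Theta_s$ therefore exists for $0\le s\le1$, is bi-Lipschitz, and moves points a bounded distance. Finally,
\[
\frac d{ds}\Theta_s^*(J_s\,d\mathrm{vol})=\Theta_s^*\big((J_1-J_0+\operatorname{div}Z)\,d\mathrm{vol}\big)=0,
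\]
so $\Theta=\Theta_1$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
All bounds in this proof depend only on $a,b,\lambda,c$.

Run the Ricci flow on $X$ and on $Y$ for a short time $s_0=s_0(a,b)$. By Shi \cite{Sh}, the new metrics are $2$-bi-Lipschitz to the old ones, and $|\nabla^m\mathrm{Rm}|\le C_ms^{-m/2}$ at time $s\le s_0$. By Kapovitch \cite{Ka}, their sectional curvatures lie in $[-4b^2,-a^2/4]$. So the new metrics are regular, and we work with them.

The density of the old volume with respect to the new one is $\exp\int_0^{s_0}\mathrm{Scal}_s\,ds$. It is bounded above and below. Its gradient is bounded too, since $s^{-1/2}$ is integrable.

Use the collars of Lemma \ref{had}, centered at $o\in X$ and at $o'=F(o)$. Their slices $S$ and $S'$ are identified with the Gromov boundaries. The quasi-isometry $F$ induces a homeomorphism $f:S\to S'$, and stability of quasi-geodesics gives \eqref{track} with a uniform bound \cite[Chapter III.H]{BrH}. The other quantities listed in Remark \ref{quant} are uniformly bounded as well. So Steps 1--3 of Section 4 apply with uniform bounds.

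Identify $S$ and $S'$ with $S^3$ by orthonormal frames. The map $\varphi_1$ then lies in a fixed compact set of diffeomorphisms of $S^3$. Lemma \ref{ucerf} joins it to an orthogonal map $\varphi_0$ by an isotopy from a bounded family. In Step 4 use this isotopy and the map
\[
G(\exp_o(s\xi))=\exp_{o'}\big(\sigma(s)\varphi_0(\xi)\big),\qquad0\le s\le1 .
\]
Here $\sigma$ is a fixed diffeomorphism of $[0,1]$ with $\sigma(s)=s$ near $0$ and $\sigma(s)=1+(s-1)/T$ near $1$. We obtain a bi-Lipschitz diffeomorphism $\Phi_0:X\to Y$ at bounded distance from $F$.

The product charts of the collars are related to normal coordinates by maps with bounded derivatives. By Step 3, the second covariant derivative of $\Phi_0$ is therefore bounded. Let $J_0$ be the density of the old volume of $X$, and let $J_1$ be the density of the pullback by $\Phi_0$ of the old volume of $Y$. Lemma \ref{vol} applies to them, and $\Phi=\Phi_0\circ\Theta$ has all the stated properties for the original metrics.
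\end{proof}

\begin{proof}[Proof of Corollary \ref{heis}]
A $K$-quasiconformal homeomorphism of the Heisenberg group is quasisymmetric, with control depending only on $K$ \cite{KR,HK}. It therefore defines a quasi-M\"obius homeomorphism of $\partial\mathbb B^2$. By \cite{Pa} (see also \cite{BS}), this is the boundary map of a quasi-isometry $F$ of the complex hyperbolic plane, whose constants depend only on $K$. Apply Theorem \ref{main}. The resulting $\Phi$ is at bounded distance from $F$, so it has the same boundary values. It thus extends to a continuous bijection of the closed ball, which is a homeomorphism.
\end{proof}

\subsection{Domains of finite type}
Let $\Omega=\{r<0\}\subset\C^2$ be a smoothly bounded pseudoconvex domain of finite type $m$. Its boundary is connected. Let $n(p)$ be the outer unit normal at $p\in\partial\Omega$. Write $v=v_H+v_N$ for the orthogonal splitting of a vector into its complex tangential and complex normal parts at $p$.

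We use Catlin's estimate \cite[Theorem 1]{Cat} in two forms. The first uses the orthogonal splitting, as in \cite[Lemma 2.2]{LPW}: for small $\delta$,
\begin{equation}\label{catlin}
K_\Omega(p-\delta n(p),v)\asymp\frac{|v_N|}{\delta}+\mu(p,\delta)|v_H|,\qquad
\mu(p,\delta)=\sum_{l=2}^m c_l(p)\,\delta^{-1/l}.
\end{equation}
Here the $c_l\ge0$ are continuous on $\partial\Omega$ and have no common zero. They come from Catlin's local coefficients by a partition of unity. Evaluating those coefficients at $p$ instead of $p-\delta n(p)$ changes $\mu$ only by $O(1)$.

The second form uses the scaling maps of \cite[\S1]{Cat}. In one of finitely many systems of linear coordinates, they are
\[
\Psi_{p,\delta}(\zeta)=\Big(p_1+\tau\zeta_1,\ p_2+d_0(p)\,\delta\zeta_2+\sum_{l=1}^md_l(p)(\tau\zeta_1)^l\Big).
\]
Here $\tau\asymp1/\mu(p,\delta)$, and the $d_l$ and $1/d_0$ are bounded. For small $\delta$ and for $\zeta$ in a fixed large ball, they have the following properties.
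\begin{enumerate}
\item[(i)] The functions $r_{p,\delta}=\delta^{-1}r\circ\Psi_{p,\delta}$ have uniformly bounded derivatives of each order, and $\partial r_{p,\delta}/\partial\operatorname{Re}\zeta_2\asymp1$.
\item[(ii)] If $r_{p,\delta}(\zeta)\le-\gamma<0$, then $K_\Omega(\Psi_{p,\delta}(\zeta),d\Psi_{p,\delta}v)\asymp|v|$, with constants depending on $\gamma$.
\end{enumerate}
The formula also shows that $\|d\Psi_{p,\delta}\|\lesssim\delta^{1/m}$ on that ball. The inverse $\Psi_{p,\delta}^{-1}$ is a polynomial map of degree at most $m$, whose first and second derivatives are $O(1/\delta)$ on $\overline\Omega$.

\begin{lemma}\label{dom}
For small $\delta_0$, the map $(p,t)\mapsto p-\delta_0e^{-t}n(p)$ is an expanding collar for $(\Omega,K_\Omega)$.
\end{lemma}

\begin{proof}
Write $\delta=\delta_0e^{-t}$. For $v\in T_p\partial\Omega$ put
\[
|v|_t^2=\delta^{-2}|v_N|^2+\mu(p,\delta)^2|v_H|^2 .
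\]
Definition \ref{collar}(1) holds with $a=1/m$ and $b=1$.

The differential of the collar map sends $(v,s)$ to $v+\delta s\,n(p)+O(\delta|v|)$. The vector $v_N$ is a real multiple of $i\,n(p)$, so it is orthogonal to $n(p)$ in the real sense. The error term contributes $O(|v|)$ to the right-hand side of \eqref{catlin}, and $|v|\lesssim\delta^{1/m}|v|_t$. Hence $K_\Omega$ is comparable to $(dt^2+|\cdot|_t^2)^{1/2}$ if $\delta_0$ is small.

By (i), near $0$ the hypersurface $\{r_{p,\delta}=0\}$ is a graph with bounded derivatives over a fixed small ball in the variables $(\zeta_1,\operatorname{Im}\zeta_2)$. Rescale this ball to $B_1$ and compose the graph map with $\Psi=\Psi_{p,\delta}$. This defines $\kappa_{p,t}$.

Let $w$ lie in the image of this chart, let $v\in T_w\partial\Omega$, and put $z=w-\delta n(w)$. The point $\Psi^{-1}(z)$ lies in a fixed ball, and $-r_{p,\delta}\asymp1$ there. By \eqref{catlin} and (ii),
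\[
|v|_t\asymp K_\Omega(z,v)\asymp|d(\Psi^{-1})_zv|\asymp|d(\Psi^{-1})_wv| .
\]
For the last comparison, note that the two vectors differ by $O(|v|)$, while $|v|\lesssim\delta^{1/m}|d(\Psi^{-1})_wv|$. So the charts are uniformly bi-Lipschitz.

Finally, suppose that the images of $\kappa_{p,t}$ and $\kappa_{q,t'}$ share a point $w$, and that $|t-t'|\le R$. Put $\delta'=\delta_0e^{-t'}$ and $z=w-\min\{\delta,\delta'\}\,n(w)$. In each of the two scaled coordinate systems, $z$ lies in a fixed ball. By (i) and (ii), in each system $K_\Omega$ is comparable to the Euclidean metric on a ball about $z$. The radius and the constants depend only on $R$.

Comparing lengths of paths that start at $z$, we see that $\Psi_{q,\delta'}^{-1}\circ\Psi_{p,\delta}$ is bounded on a ball about $\Psi_{p,\delta}^{-1}(z)$ whose radius depends only on $R$. This map is a polynomial of degree at most $m^2$, so its coefficients are bounded in terms of $R$. The transition map is its composition with a graph map and a linear map. This gives Definition \ref{collar}(2).
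\end{proof}

\begin{proof}[Proof of Theorem \ref{kob}]
Give both domains the collars of Lemma \ref{dom}. Their Kobayashi distances are complete and Gromov hyperbolic, and their Gromov compactifications are the Euclidean closures \cite{Fi}. So $F$ induces a homeomorphism $f:\partial\Omega_1\to\partial\Omega_2$.

By Lemma \ref{level}, the normal segments are uniform quasi-geodesic rays. The image under $F$ of the ray ending at $p$ is a uniform quasi-geodesic ray ending at $f(p)$, and it starts in a fixed bounded set. Stability of quasi-geodesics gives \eqref{track}. The first assertion now follows from Theorem \ref{straight}.

If the closures are diffeomorphic to the closed ball, then so are the compact parts $X_0$ and $Y_0$. By Theorem \ref{moise}, $f$ is a uniform limit of diffeomorphisms. By Theorem \ref{cerf}, each of these extends to a diffeomorphism $X_0\to Y_0$. Hence the second part of Theorem \ref{straight} applies. Since the Kobayashi distance is the length distance of $K_\Omega$, the resulting diffeomorphism is bi-Lipschitz.
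\end{proof}

\end{document}
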